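\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\newtheorem{con}{Condition}[section]
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\mE{\mathbb E}\def\mP{\mathbb P}\def\mR{\mathbb R}\def\mT{\mathbb T}\def\mZ{\mathbb Z}\def\mN{\mathbb N}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cR{\mathcal R}\def\cZ{\mathcal Z}
\def\ek{\mathbf e_k}

\title{\bf Well-posedness of Inviscid 2D Hydrodynamics type Systems in the Energy Space with L\'evy Noises of Transport Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
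\noindent
The variational theory of stochastic 2D hydrodynamics type systems requires a gradient noise to be strictly weaker than the viscosity. This paper treats the borderline case of an inviscid fluid with transport noise. We prove that an arbitrarily small Kraichnan type noise with a logarithmic spectral tail makes the 2D Euler equations globally well posed for every initial velocity of finite energy, and that the vanishing viscosity limit holds. Uniqueness holds in the regularity class given by the energy estimate. A parallel result covers ideal MHD, the inviscid Boussinesq system, and the SQG and IPM equations. For the classical Kraichnan noise of exponent $\alpha<1/2$, the Euler equations are unconditionally globally well posed for velocities in the critical space $H^{2\alpha}$, which contains vortex sheets when $\alpha<1/4$. The noise may be Gaussian or of jump type.
\end{abstract}

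\section{Introduction}

A multiplicative noise that depends on the gradient of the solution competes with the viscosity. Consider a 2D hydrodynamics type system in the sense of \cite{CM}, driven by a Wiener process and a compensated Poisson random measure:
\[
du+\cA u\,dt+B(u,u)\,dt=\Psi(u)\,dW+\int_{\cZ}G(u(t-),z)\,\widetilde\eta(dz,dt).
\]
Peng, Yang and Zhai \cite{PYZ} proved well-posedness for all data of finite energy under the assumption
\begin{equation}\label{PYZ}
\|\Psi(v_1)-\Psi(v_2)\|^2_{\mathcal L_2}+\int_\cZ|G(v_1,z)-G(v_2,z)|^2\nu(dz)\le L_1|v_1-v_2|^2+L_2|\cA^{1/2}(v_1-v_2)|^2
\end{equation}
with $L_2<2$, together with the corresponding growth bound. They remarked that well-posedness appears to fail without the strict inequality. Strict coercivity is also assumed in the frameworks of \cite{BLZ,RSZ,BGV}.

The endpoint $L_2=2$ contains a central problem of stochastic fluid dynamics. Let $\omega=\operatorname{curl}u$ solve
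\begin{equation}\label{Euler}
d\omega+u\cdot\nabla\omega\,dt+\sum_i\xi_i\cdot\nabla\omega\circ dW^i=\eps\Delta\omega\,dt,
\end{equation}
where the $\xi_i$ are divergence free and $\sum_i\xi_i\otimes\xi_i=2\kappa I$. In It\^o form one has $\cA=-(\kappa+\eps)\Delta$ and $L_2=2\kappa/(\kappa+\eps)$. Thus $L_2<2$ corresponds to the Navier--Stokes equations, and $L_2=2$ to the Euler equations.

Without noise, the Euler equations are ill posed in the energy space. Uniqueness holds for bounded vorticity \cite{Yud}. However, a flat vortex sheet gives rise to infinitely many solutions satisfying the energy inequality \cite{Sz}, and so does a dense set of data in $L^2$ \cite{SW}. Uniqueness also fails in $C([0,T];H^s)$ for every $s<1/3$ \cite{GR}. Whether a transport noise can remove such pathologies has been a guiding question since \cite{FGP}; see \cite{Fl}.

One approach lets the noise concentrate on ever higher frequencies. The solutions of \eqref{Euler} then approach a solution of the deterministic Navier--Stokes equations \cite{Ga,FGL}. This gives no uniqueness for a fixed noise. A second approach uses Girsanov's theorem, and gives uniqueness in law for regularized variants of the Euler equations \cite{GL}.

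The closest work is that of Coghi and Maurelli \cite{CoMa}. They discovered that the rough Kraichnan noise of exponent $\alpha$ produces a gain of regularity in the energy estimate. They deduced the existence of probabilistically weak solutions for data of finite energy, and pathwise uniqueness for some unbounded vorticities. The range of parameters was extended in \cite{JL,BGM,BG}. These uniqueness results assume that
\begin{itemize}
\item[(U)] the vorticity belongs to $L^p$ for some $p>1$, large enough in terms of $\alpha$.
\end{itemize}
This excludes vortex sheets, and all the more so general data of finite energy.

The purpose of this paper is to remove (U). We obtain the following results, on the torus and on the plane.
\begin{enumerate}
\item Suppose that the energy of the noise above frequency $r$ decays like $(\log r)^{-a}$, with $0<a\le1/2$. Then \eqref{Euler} with $\eps=0$ is globally well posed for \emph{every} $u_0\in L^2$. The viscous solutions converge to its solution in $L^2$, locally uniformly in time, without passing to a subsequence.
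\item For the Kraichnan noise of exponent $\alpha<1/2$, the same holds in $H^s$ for $2\alpha\le s<1$, and uniqueness holds among \emph{all} solutions with paths in $C([0,T];H^s)$. For the logarithmic noise this is true for every $s\in(0,1)$.
\item For $0<a<1/2$, well-posedness in the energy space holds for a general class of inviscid systems with a formally energy-conserving transport noise. The class includes ideal MHD and the Boussinesq, SQG and IPM equations.
\end{enumerate}
The intensity of the noise may be arbitrarily small. In the It\^o equations, the Brownian motions may be replaced by square integrable L\'evy processes. We also treat a pure jump transport noise, which rearranges the vorticity by smooth area-preserving maps. To our knowledge, no transport noise was previously known to make the Euler equations well posed for all data of finite energy.

At the endpoint, the noise leaves a dissipation that is weaker than the Laplacian by a factor $(\log r)^{-a}$. Since $L^2$ is already critical for the 2D Navier--Stokes equations, the problem is supercritical, and differences of solutions cannot be estimated in $L^2$ in the usual way. We use two observations. First, the noise is coercive for a whole family of Fourier weights, and for slowly varying weights the nonlinear flux gains a full logarithm. Second, in $H^{-1/2}$ the difference of two solutions loses only one logarithm, which an Osgood argument can absorb.

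Several ingredients come from earlier work. Coercivity of the Kraichnan noise in negative Sobolev norms of the transported quantity is due to \cite{CoMa,GGM}; our short proof of it uses the Zakharov transformation \cite{ZLF}. The Osgood argument goes back to \cite{Yud}. Logarithmically supercritical dissipation was studied, for smooth deterministic solutions, in \cite{Tao,BMR}. The splitting used for unconditional uniqueness is familiar from \cite{FLT,LM}.

Section \ref{S2} introduces the equations and states the results. Section \ref{S3} contains the proofs.

\section{Preliminaries and Main Results}\label{S2}

Let $(\Omega,\mathcal F,\mathbb F,\mP)$ be a filtered probability space with the usual conditions. All driving processes have independent increments relative to $\mathbb F$.

Let $D=\mR^2$ or $D=\mT^2=(\mR/2\pi\mZ)^2$. Frequencies $n,l,k$ range over $\mR^2$ or $\mZ^2$, and $dn$ is the Lebesgue or the counting measure. The Fourier transform is unitary. Let $L^2_{\rm sol}$ be the space of divergence free fields in $L^2(D;\mR^2)$, with mean zero if $D=\mT^2$. The state space $H$ is a finite product of copies of $L^2(D)$ and $L^2_{\rm sol}$, with scalar product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$. We write $\Pi$ for the $L^2$-orthogonal projection onto $H$, and $\Pi(n)$ for its symbol. Let $H_c$ be the set of elements of $H$ with bounded Fourier support.

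A \emph{weight} is a positive $C^1$ function $m$ on $[0,\infty)$. We write $m(n)=m(|n|)$, and $mu$ for the action of this Fourier multiplier. Set
\[
[r]=3+r,\qquad \lambda(r)=\log[r],\qquad |u|_m^2=\int m|\widehat u|^2dn,\qquad \|u\|_m^2=\int[n]^2m|\widehat u|^2dn .
\]
The space $H^s$ is the completion of $H_c$ for the norm $|u|_{H^s}=|u|_{[\cdot]^{2s}}$.

For $\eps\in[0,1]$ we study the equation
\begin{equation}\label{eq}
\left\{\begin{aligned}
&du+\big(\cA u-\eps\Delta u+B(u,u)+\cR u\big)dt=\Psi(u)\,dW+\int_\cZ G(u(t-),z)\,\widetilde\eta(dz,dt),\\
&u(0)=u_0\in H.
\end{aligned}\right.
\end{equation}
From now on, $\cA$ denotes only the correction term that belongs to the noise. The case of main interest is $\eps=0$.

\begin{con}\label{conB}
The operator $\cR:H\to H$ is a Fourier multiplier with bounded symbol. The map $B:H_c\times H_c\to H_c$ is bilinear and satisfies:
\begin{itemize}
\item[(B1)] $\langle B(u,v),w\rangle=-\langle B(u,w),v\rangle$;
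\item[(B2)] there are trilinear forms $\mathfrak b(n,l)$, of norm at most $C\min(|n|,|l|)$, such that
\[
\langle B(u,v),w\rangle=\iint\mathfrak b(n,l)\Big(\widehat u(l-n),\widehat v(n),\overline{\widehat w(l)}\Big)\,dn\,dl .
\]
\end{itemize}
\end{con}

\begin{Rem}
If $u$ is divergence free, then $\widehat u(l-n)\cdot n=\widehat u(l-n)\cdot l$. Hence Condition \ref{conB} covers the following models.
\begin{itemize}
\item Euler: $H=L^2_{\rm sol}$, $B(u,v)=\Pi(u\cdot\nabla v)$ and $\cR=0$.
\item Ideal MHD: $H=(L^2_{\rm sol})^2$ and $B((u,b),(u',b'))=\Pi(u\cdot\nabla u'-b\cdot\nabla b',\,u\cdot\nabla b'-b\cdot\nabla u')$.
\item Boussinesq: $H=L^2_{\rm sol}\times L^2$, $B((u,\vartheta),(u',\vartheta'))=\Pi(u\cdot\nabla u',\,u\cdot\nabla\vartheta')$, and $\cR$ is the buoyancy term.
\item Active scalars: $H=L^2$ and $B(\vartheta,\vartheta')=\mathcal T\vartheta\cdot\nabla\vartheta'$, where $\mathcal T$ is a bounded multiplier with divergence free values. This includes the surface quasi-geostrophic (SQG) and incompressible porous media (IPM) equations.
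\end{itemize}
\end{Rem}

The noise is described by its spectrum $q$. Only the behaviour of $q$ at infinity matters.

\begin{con}\label{conq}
The function $q\ge0$ is radial, measurable and bounded, with $q(0)=0$. For some $c_0>0$ we have $q(k)\sim c_0|k|^{-2}\theta_*(k)$ as $|k|\to\infty$, where one of the following holds.
\begin{itemize}
\item[(H1)] (Logarithmic tail) $\theta_*=\lambda^{-1-a}$ with $a>0$. We then put $\theta=\lambda^{-a}$ and $\alpha=0$.
\item[(H2)] (Kraichnan) $\theta_*=[\cdot]^{-2\alpha}$ with $0<\alpha<1/2$. We then put $\theta=\theta_*$.
\end{itemize}
\end{con}

In both cases $\int_{|k|>r}q\,dk$ is comparable to $\theta(r)$. Put $4\kappa=\int q\,dk$ and $\ek=k^\perp/|k|$, where $(k_1,k_2)^\perp=(-k_2,k_1)$. Let $\xi_i$ be bounded continuous divergence free fields with
\begin{equation}\label{cov}
\sum_i\xi_i(x)\otimes\xi_i(y)=\int q(k)\,\ek\otimes\ek\cos(k\cdot(x-y))\,dk .
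\end{equation}
An orthonormal basis of the reproducing kernel space has this property. We choose it so that each $\xi_i$ has its frequencies in one annulus $K-1<|k|\le K$, $K\in\mN$. By invariance under $k\mapsto k^\perp$, the matrix \eqref{cov} equals $2\kappa I$ at $x=y$.

Let $L^i$ be independent centred real L\'evy processes with $\mE[L^i(1)^2]=1$. We consider three noises. By the L\'evy--It\^o decomposition, the first two have the form used in \eqref{eq}.
\begin{itemize}
\item[(V)] \emph{Transport of vorticity.} Here $H=L^2_{\rm sol}$ and $\omega=\operatorname{curl}u$. The noise is $\sum_i\cG_iu(t-)\,dL^i$ with $\cG_iu=-\Pi(\omega\xi_i^\perp)$, and $\cA=-\kappa\Delta$. Note that $\operatorname{curl}\cG_iu=-\xi_i\cdot\nabla\omega$. For Brownian $L^i$ this is the It\^o form of \eqref{Euler}, which is the usual meaning of that equation for rough $\xi_i$ \cite{LJR,CoMa}.

\item[(E)] \emph{Energy-conserving transport.} Here $H$ is arbitrary. The noise is $\sum_i\cG_iu(t-)\,dL^i$ with $\cG_iu=-\Pi(\xi_i\cdot\nabla u)$, and $\cA=\frac12\sum_i\cG_i^*\cG_i$. For Brownian $L^i$ this is the It\^o form of the Stratonovich noise $\sum_i\cG_iu\circ dL^i$.

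\item[(J)] \emph{Transport of vorticity by jumps.} Here $H=L^2_{\rm sol}$ and (H1) holds. The marks are $z=(k,\varphi)$ with $|k|\ge1$ and $\varphi\in[0,2\pi)$, and
\[
\nu(dz)=|k|^2q(k)\,dk\,\frac{d\varphi}{2\pi},\qquad \Phi_z(x)=x+|k|^{-1}\ek\sin(k\cdot x+\varphi).
\]
At each jump, $\omega$ is replaced by $\omega\circ\Phi_z$. Thus $\Psi=0$, $\operatorname{curl}G(u,z)=\omega\circ\Phi_z-\omega$, and $\cA u=-\int G(u,z)\nu(dz)$, where one integrates first in $\varphi$.
\end{itemize}

Lemmas \ref{Lnoise} and \ref{LB} show that all terms in the next definition make sense.

\begin{definition}
An adapted process $u$ is a \emph{solution} of \eqref{eq} if, for some $s\in(0,1)$, almost surely:
\begin{itemize}
\item[(S1)] $u\in L^\infty(0,T;H)\cap L^2(0,T;H^s)$ for all $T$, and $u$ is c\`adl\`ag in $H^{s-1}$;
\item[(S2)] the integrated form of \eqref{eq} holds in $H^{s-2}$ for all $t\ge0$.
\end{itemize}
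A solution is \emph{regular} if in addition
\begin{equation}\label{reg}
\int_0^T\|u\|_\mu^2\,dt<\infty\quad\text{a.s. for all }T,\qquad\text{where }\mu=\frac1{\theta\lambda}.
\end{equation}
\end{definition}

Under (H1) with $a\le1/2$ we have $\mu=\lambda^{a-1}$. So \eqref{reg} is then weaker, by a logarithm, than the condition $u\in L^2(0,T;H^1)$ of the viscous theory.

\begin{thm}\label{T1}
Consider the Euler nonlinearity with the noise (V) or (J), under Condition \ref{conq}. Assume that either
\[
\text{\rm(a)}\ \ s=0\text{ and (H1) holds with }a\le\tfrac12,\qquad\text{or}\qquad\text{\rm(b)}\ \ 0<s<1\text{ and }s\ge2\alpha .
\]
Then the following hold for all $u_0\in H^s$, $\eps\in[0,1]$ and $T>0$.
\begin{itemize}
\item[(i)] Equation \eqref{eq} has a unique regular solution $u$. It is adapted to the filtration of the noise and is c\`adl\`ag in $H^s$. If the noise is Gaussian, it is continuous in $H^s$.
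\item[(ii)] In case (b), every solution with c\`adl\`ag paths in $H^s$ is equal to $u$.
\item[(iii)] If $u_0^j\to u_0$ in $H^s$ and $\eps_j\to\eps$, then the corresponding regular solutions satisfy $\sup_{t\le T}|u^j(t)-u(t)|_{H^s}\to0$ in probability.
\item[(iv)] Almost surely, $\sup_{0<t\le T}t\,|\omega(t)|_{L^2}<\infty$.
\end{itemize}
\end{thm}

\begin{thm}\label{T2}
Assume Conditions \ref{conB} and \ref{conq}, with (H1) and $a<1/2$, and consider the noise (E). For every $u_0\in H$ and $\eps\in[0,1]$, equation \eqref{eq} has a unique regular solution, and it is adapted to the filtration of the noise. If $u_0^j$ is bounded in $H$, $u_0^j\to u_0$ in $H^{-1/2}$ and $\eps_j\to\eps$, then for all $\delta,T>0$,
\[
\sup_{t\le T}|u^j-u|^2_{H^{-\delta}}+\int_0^T|u^j-u|^2_{H^{1-\delta}}\,dt\to0\quad\text{in probability.}
\]
\end{thm}

The inviscid solution of Theorem \ref{T1} can also be reached without any viscosity. Keep only the part of the noise with $|k|\le K$, and change $\cA$ accordingly. For smooth data, the vorticity is then rearranged by area-preserving diffeomorphisms, so the enstrophy is conserved. This is clear for (J); for Brownian (V) see \cite{BFM}.

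\begin{proposition}\label{Pcut}
Consider the Euler nonlinearity with the noise (V) or (J), under Condition \ref{conq}. Let $\eps=0$ and $u_0\in H^1$. Let $u^K$, $K\in\mN$, be solutions of the equations with truncated noise, starting from $u_0$, such that $|\omega^K(t)|_{L^2}\le|\omega_0|_{L^2}$. Then $\sup_{t\le T}|u^K-u|_{H^s}\to0$ in probability for all $s<1$ and $T>0$.
\end{proposition}

\begin{Rem}
For $\eps=0$, the noises (V) and (E) are exactly at the endpoint of \eqref{PYZ}. For (E) we have $\sum_i|\cG_iv|^2=2|\cA^{1/2}v|^2$. For (V), Lemma \ref{Lnoise} gives \eqref{PYZ} with $L_2=2$, while \eqref{EV} gives
\[
\sum_i|\cG_iv|^2-2|\cA^{1/2}v|^2\ge-\int|n|^2|\widehat v(n)|^2\int q(k)\min(1,2|k|/|n|)\,dk\,dn .
\]
The inner integral tends to zero as $|n|\to\infty$, so no $L_2<2$ is possible.
\end{Rem}

\begin{Rem}
Under (H2) the noise has the scaling of $(-\Delta)^{1-\alpha}$, so $H^{2\alpha}$ is the critical space. A velocity of finite energy with vorticity in $L^p$, $1<p<2$, belongs to $H^{2-2/p}$. Such data are covered when $\alpha\le1-1/p$. A classical vortex sheet has velocity in $BV\cap L^\infty$, hence in $H^s$ for all $s<1/2$. It is covered when $\alpha<1/4$, and by (iv) its vorticity is square integrable at all positive times.
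\end{Rem}

\begin{Rem}
The restriction $a\le1/2$ says that $\int^\infty\theta(r)^2dr/r=\infty$, which is the condition of \cite{Tao}. We do not prove that it is necessary. We also do not claim that uniqueness holds for $s=0$ without \eqref{reg}.
\end{Rem}

\section{Proofs of the Main Results}\label{S3}

{\bf Notations:}

The letters $c,C$ denote positive constants, and $M$ denotes a real local martingale starting from zero. They may change from line to line. Let $P_N$ be the projection onto the frequencies $|n|\le N$, with $P_\infty=I$ and $P_N^\perp=I-P_N$. We put $m_0=[\cdot]^{-1}$, so that $|\cdot|_{m_0}$ is the norm of $H^{-1/2}$. Set
\[
\Gamma_m(u)=\|m^{1/2}\Psi(u)\|_{\mathcal L_2}^2+\int_\cZ|G(u,z)|_m^2\,\nu(dz),\qquad \cE_m(u)=\Gamma_m(u)-2\langle\cA u,mu\rangle .
\]
For (V) and (E) we have $\Gamma_m(u)=\sum_i|\cG_iu|_m^2$. We say that the noise is \emph{coercive at $m$} if
\begin{equation}\label{coer}
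\cE_m(u)\le-c\|u\|^2_{\theta m}+C|u|_m^2 .
\end{equation}
A weight is \emph{slow} if $|m'(r)|\le Cm(r)/([r]\lambda(r))$. It is \emph{admissible} if
\[
-2<\inf_r\frac{rm'}m\le\sup_r\frac{rm'}m\le2\qquad\text{and}\qquad\rho:=\lim_{r\to\infty}\frac{rm'}{m}\ \text{ exists in }(2\alpha-2,2).
\]
Functional inequalities are proved on $H_c$ and extended by density.

We use two standard facts. The first is It\^o's formula for the squared norm \cite{GK}, in the triple $H^s\subset H^{s-1}\subset H^{s-2}$. Let $w=w_0+\int_0^\cdot f\,dt+X$, where $w\in L^2(0,T;H^s)$ and $f\in L^2(0,T;H^{s-2})$ a.s., and $X$ is a locally square integrable martingale in $H^{s-1}$. Then $w$ is c\`adl\`ag in $H^{s-1}$, and with $m=[\cdot]^{2s-2}$,
\[
d|w|_m^2=2\langle f,mw\rangle\,dt+d\langle X\rangle+dM ,
\]
where $\langle X\rangle$ is the predictable quadratic variation in $H^{s-1}$.

The second follows by optional stopping applied to $e^{-Ct}Y$. Let $Y,U,F\ge0$ satisfy $dY+U\,dt\le(CY+F)\,dt+dM$ up to a stopping time $\tau\le T$. Then for all $\zeta>0$,
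\begin{equation}\label{Gr}
\max\Big\{\zeta\,\mP\big(\sup_{t\le\tau}Y>\zeta\big),\ \mE\int_0^\tau U\,dt\Big\}\le e^{CT}\,\mE\Big[Y(0)+\int_0^\tau F\,dt\Big].
\end{equation}

{\bf Main ideas:}

{\it Step 1: The noise.} The form $\cE_m$ is given by the generator of a jump process on frequencies. Jumps to high frequencies dominate, which yields \eqref{coer}. See Lemma \ref{Lnoise}.

{\it Step 2: The nonlinearity.} We estimate $B$ in weighted norms, using the cancellation (B1). See Lemma \ref{LB}.

{\it Step 3: A priori estimates.} We bound the Galerkin approximations uniformly in the viscosity. See Proposition \ref{Papr}.

{\it Step 4: Stability.} An Osgood estimate in $H^{-1/2}$ gives convergence of the approximations, uniqueness and continuous dependence. See Proposition \ref{Pstab}. Unconditional uniqueness is Proposition \ref{Punc}.

\begin{lemma}\label{Lnoise}
For each of the three noises, $\cA$ is a multiplier with $0\le\cA(n)\le\kappa|n|^2$, and
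\begin{equation}\label{bdd}
\Gamma_{[\cdot]^{2s-2}}(u)\le C|u|_{H^s}^2,\qquad 0<s\le1 .
\end{equation}
Moreover:
\begin{itemize}
\item[(1)] The noises (V) and (J) are coercive at every admissible weight, and $\cE_{|\cdot|^2}=0$.
\item[(2)] Under (H1), the noise (E) is coercive at $m_0$ and at $\lambda^{-\gamma}$ for $0<\gamma\le1$, and $\cE_1=0$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The kernels.} Put $Q(n,dl)=Q(n,l)\,dl$, where, with $k=l-n$,
\[
Q(n,l)=q(k)(n\cdot\ek)^2=q(l-n)\frac{(n\cdot l^\perp)^2}{|l-n|^2}\le q(k)\min(|n|,|l|)^2 .
\]
Its total mass is $2\kappa|n|^2$. By \eqref{cov}, every scalar function $g$ satisfies
\[
\sum_i|\widehat{\xi_i\cdot\nabla g}(l)|^2=\int Q(n,l)|\widehat g(n)|^2dn .
\]
Hence, for (V),
\begin{equation}\label{EV}
\cE_m(u)=\int|\widehat\omega(n)|^2\int\big(h(l)-h(n)\big)Q(n,dl)\,dn,\qquad h(r)=\frac{m(r)}{r^2}.
\end{equation}
For (E), the same computation gives $2\cA(n)=\int\Pi(n)\Pi(l)\Pi(n)\,Q(n,dl)$ and
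\begin{equation}\label{EE}
\cE_m(u)=\iint|\Pi(l)\widehat u(n)|^2\big(h(l)-h(n)\big)Q(n,dl)\,dn,\qquad h=m .
\end{equation}

For (J), let $J_p$ be the Bessel functions and put $y=n\cdot\ek/|k|$. Then
\[
e^{in\cdot\Phi_z(x)}=\sum_{p\in\mZ}J_p(y)\,e^{ip\varphi}e^{i(n+pk)\cdot x}.
\]
Thus $\cA(n)=\int_{|k|\ge1}|k|^2q(k)(1-J_0(y))\,dk$, and $0\le1-J_0(y)\le y^2/4$. We use orthogonality in $\varphi$ and the identity $(1-J_0)^2-2(1-J_0)=-\sum_{p\ne0}J_p^2$. This gives \eqref{EV} again, now with
\[
Q(n,dl)=\int_{|k|\ge1}|k|^2q(k)\sum_{p\ne0}J_p(y)^2\,\delta_{n+pk}(dl)\,dk .
\]
None of these kernels charges $l=0$. Taking $h=1$ proves the two identities in (1) and (2).

\emph{Transfer to lower frequencies.} We claim that for $0<b<4$,
\begin{equation}\label{down}
\int_{|l|\le|n|}\Big(\frac{|n|^b}{|l|^b}-1\Big)Q(n,dl)\le C[n]^2\theta_*(n).
\end{equation}
Consider first (V) and (E). The region $|l|\ge|n|/2$ contributes at most
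\[
C|n|\int_{|k|\le2|n|}|k|q(k)\,dk\le C[n]^2\theta_*(n),
\]
where we used $\alpha<1/2$. In the region $|l|<|n|/2$ we have $Q(n,l)\le C[n]^{-2}\theta_*(n)|l|^2$. Since $\int_{0<|l|\le|n|}|l|^{2-b}dl\le C|n|^{4-b}$, the claim follows.

For (J), the region $|n|/6\le|l|\le|n|$ contributes at most $C\int_{|k|\le2|n|}|k|^2q\,dk\le C[n]^2\theta_*(n)$. Now let $l=n+pk$ with $|l|<|n|/6$. Then $|pk|\ge|n|/2$, and $|y|=|l\cdot\ek|/|k|\le2|p||l|/|n|$. Therefore
\[
|J_p(y)|\le\frac{(|y|/2)^{|p|}}{|p|!}\le\Big(\frac{e|l|}{|n|}\Big)^{|p|}\le C2^{-|p|}\frac{|l|}{|n|},\qquad |k|^2q(k)\le C|p|^{1+a}\theta_*(n).
\]
For fixed $p$ the map $k\mapsto l$ is injective, and on $\mR^2$ its Jacobian is at least one. Summing over $p$, this region contributes at most $C\theta_*(n)\int_{0<|l|\le|n|}(|n|/|l|)^{b-2}dl$. This proves \eqref{down}.

For every weight in the lemma, $h$ is nonincreasing and $r^bh(r)$ is nondecreasing for some $b<4$. So the frequencies $|l|>|n|$ give a nonpositive contribution to $\cE_m(u)$, and by \eqref{down} the others give at most $C\|u\|^2_{\theta_*m}$. Since $\Gamma_m(u)=\cE_m(u)+2\langle\cA u,mu\rangle$, we obtain \eqref{bdd}. Bounded frequencies $n$ contribute at most $C|u|_m^2$ to $\cE_m(u)$. It remains to prove \eqref{coer} for large $|n|$.

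\emph{Coercivity under (H1).} For the weights in (1) and (2) we have $h(r^2)\le(1-c)h(r)$ for large $r$. Consider those $k$ with $|k|\ge|n|^2$ whose angle with $n$ lies in $[\pi/6,\pi/3]$, and let $l=n+k$. Then $|l|\ge|n|^2$ and $(n\cdot\ek)^2\ge|n|^2/4$. The angle between $l$ and $n$ is at most $\pi/3$, so $|\Pi(l)\widehat u(n)|^2\ge|\widehat u(n)|^2/4$. For (J) we also have $J_1(y)^2\ge y^2/8$, because $|y|\le1$.

The integral of $q$ over these $k$ is at least $c\theta(|n|^2)\ge c\theta(n)$. Thus the integrand with respect to $dn$ in \eqref{EV} or \eqref{EE} is at most
\[
\big(C\theta_*(n)-c\theta(n)\big)[n]^2m(n)|\widehat u(n)|^2 .
\]
Since $\theta_*=\theta/\lambda$, this proves \eqref{coer}.

\emph{Coercivity of (V) under (H2).} Let $\gamma=2-\rho\in(0,4-2\alpha)$. For a unit vector $\mathbf e$, put $Q_0(x)=|x-\mathbf e|^{-4-2\alpha}(\mathbf e\cdot x^\perp)^2$. We claim that, as $|n|\to\infty$,
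\begin{equation}\label{lim}
|n|^{2\alpha-2}\int\Big(\frac{h(l)}{h(n)}-1\Big)Q(n,l)\,dl\longrightarrow c_0\int_{\mR^2}\big(|x|^{-\gamma}-1\big)Q_0(x)\,dx .
\end{equation}
The right side converges absolutely and does not depend on $\mathbf e$.

To prove \eqref{lim}, write $l=|n|x$ and $\mathbf e=n/|n|$. By the bounds used for \eqref{down} and the tail bound on $q$, the regions $|x-\mathbf e|<\delta$, $|x|<\delta$ and $|x|>1/\delta$ contribute in the limit at most $C\delta^{1-2\alpha}$, $C\delta^{4-b}$ and $C\delta^{2\alpha}$ in absolute value. On the remaining region, $h(l)/h(n)-|x|^{-\gamma}$ and $|n|^{2\alpha}Q(n,l)-c_0Q_0(x)$ tend to zero uniformly. On the torus, the resulting Riemann sums converge uniformly in $\mathbf e$. This proves \eqref{lim}.

Finally, $Q_0(x/|x|^2)=|x|^{2\alpha}Q_0(x)$. Applying the inversion $x\mapsto x/|x|^2$ to the part $|x|<1$, the integral on the right of \eqref{lim} becomes
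\[
\int_{|x|>1}\big(|x|^{-\gamma}-1\big)\big(1-|x|^{\gamma+2\alpha-4}\big)Q_0(x)\,dx .
\]
This is negative because $0<\gamma<4-2\alpha$, and \eqref{coer} follows.
\end{proof}

\begin{lemma}\label{LB}
Assume Condition \ref{conB}, and write $T_m(v,w)=|\langle B(v,w),mw\rangle|+|\langle B(w,v),mw\rangle|$. For $0<s<1$,
\begin{align}
|B(u,v)|_{H^{s-2}}&\le C|u|\,|v|_{H^s},\label{B0}\\
|\langle B(u,u),mu\rangle|&\le C|u|\,\|u\|^2_{m/\lambda}&&\text{if $m$ is slow},\label{Bslow}\\
|\langle B(u,u),mu\rangle|&\le C|u|_m\|u\|^2_{\sqrt m}&&\text{if $m$ is admissible and nondecreasing},\label{Bpos}\\
T_{m_0}(v,w)&\le C\|v\|_\mu\,\|w\|_{\theta m_0}\,|w|_{\lambda m_0},\label{Bdiff}\\
T_{[\cdot]^{2s-2}}(v,w)&\le C|v|_{H^\sigma}|w|^2_{H^{s-\sigma/2}}&&\text{if }0<\sigma<2s.\label{Bunc}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{B0}, bound $\mathfrak b$ by $C|l|$ and pass to the functions with Fourier transforms $|\widehat u|$, $|\widehat v|$ and $|l||\widehat w|$. Then use H\"older's inequality and the embeddings $H^s\subset L^{2/(1-s)}$ and $H^{1-s}\subset L^{2/s}$.

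For a kernel $\cK\ge0$, let
\[
I(\cK)=\iint\cK(n,l)\,|\widehat v(l-n)|\,|\widehat w(n)|\,|\widehat w(l)|\,dn\,dl .
\]
By (B1), $2\langle B(v,w),mw\rangle=\langle B(v,w),mw\rangle-\langle B(v,mw),w\rangle$. So (B2) gives
\begin{align*}
|\langle B(v,w),mw\rangle|&\le CI(\cK_1),&\cK_1&=\min(|n|,|l|)\,|m(n)-m(l)|,\\
|\langle B(w,v),mw\rangle|&\le CI(\cK_2),&\cK_2&=\min(|l-n|,|l|)\,m(l).
\end{align*}

Let $A_{-1}=\emptyset$, $A_0=\{|n|\le1\}$ and $A_j=\{2^{j-1}<|n|\le2^j\}$ for $j\ge1$. Let $v_j$ be the $L^2$ norm of $\widehat v$ on $A_{j-1}\cup A_j$, and define $w_j,u_j$ in the same way. We split $I(\cK)$ according to the shells that contain $l-n$, $n$ and $l$. Let $i$ be the smallest and $j$ the largest of the three indices. The remaining index is $j-1$ or $j$. Call the configuration of \emph{type I} if $l-n\in A_i$, and of \emph{type II} otherwise.

Suppose that $\cK\le k'_{ij}$ for type I and $\cK\le k''_{ij}$ for type II. We apply Young's convolution inequality, with the $L^1$ norm on the lowest shell, and obtain
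\begin{equation}\label{dy}
I(\cK)\le C\sum_{i\le j}2^i\big(k'_{ij}\,v_iw_j^2+k''_{ij}\,w_iv_jw_j\big).
\end{equation}

\emph{Proof of \eqref{Bslow} and \eqref{Bpos}.} Let $\chi=m/\lambda$ in the first case and $\chi=m$ in the second. In both cases $|m'(r)|\le C\chi(r)/[r]$, $\chi(2r)\le C\chi(r)$, and $\chi(r)\le C([r']/[r])^{1/4}\chi(r')$ for $r\le r'$. Integrating $m'$, we get for $|n|\le|l|$
\[
\cK_1\le C\chi(l)\,([l]/[n])^{1/4}\min(|n|,|l-n|).
\]
The kernel $\cK_1$ is symmetric, so $\cK_1\le C\chi(2^j)2^i2^{(j-i)/4}$ for both types. By \eqref{dy},
\[
|\langle B(u,u),mu\rangle|\le C\sum_j4^j\chi(2^j)\,u_j^2\sum_{i\le j}2^{-7(j-i)/4}u_i .
\]
The bound $u_i\le|u|$ gives \eqref{Bslow}. For \eqref{Bpos} we use $u_i\le C2^{j-i}m(2^j)^{-1/2}|u|_m$, which follows from $rm'\le2m$.

\emph{Proof of \eqref{Bdiff} and \eqref{Bunc}.} Let $m=[\cdot]^{2s-2}$. For both $\cK_1$ and $\cK_2$ we may take
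\[
k'_{ij}=C2^i2^{(2s-2)j},\qquad k''_{ij}=C\big(2^{(2s-1)i}+2^{(2s-1)j}\big).
\]
For \eqref{Bunc}, put $r=s-\sigma/2\in(0,s)$ and $W_j=2^{rj}w_j$. Using $v_j\le C2^{-\sigma j}|v|_{H^\sigma}$ in \eqref{dy}, we get
\[
T_m(v,w)\le C|v|_{H^\sigma}\sum_{i\le j}\Big(2^{-(2-\sigma)(j-i)}W_j^2+\big(2^{-(2s-r)(j-i)}+2^{-(1-r)(j-i)}\big)W_iW_j\Big).
\]
All three decay rates are positive, so the sum is at most $C\sum_jW_j^2$.

For \eqref{Bdiff}, take $s=1/2$ and $W_j=2^{-j/2}w_j$. Write $\theta_j=\theta(2^j)$ and $\lambda_j=\lambda(2^j)$. By the definition of $\mu$,
\[
v_j\le C2^{-j}(\theta_j\lambda_j)^{1/2}\|v\|_\mu,\qquad\sum_{i\le j}4^iv_i\le C2^j(\theta_j\lambda_j)^{1/2}\|v\|_\mu .
\]
Hence \eqref{dy} yields
\[
T_{m_0}(v,w)\le C\|v\|_\mu\sum_j\big(2^j\theta_j^{1/2}W_j\big)\sum_{i\le j}2^{-3(j-i)/2}\lambda_j^{1/2}W_i .
\]
Since $\lambda_j\le C(1+j-i)\lambda_i$, the double sum is at most $C(\sum_j4^j\theta_jW_j^2)^{1/2}(\sum_i\lambda_iW_i^2)^{1/2}$. This is \eqref{Bdiff}.
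\end{proof}

We now introduce the approximations. For $N<\infty$, consider in $P_NH$ the equation
\begin{equation}\label{Gal}
du+\big(\cA u-\eps\Delta u+P_NB(u,u)+\cR u\big)dt=P_N\Psi(u)\,dW+\int_\cZ P_NG(u(t-),z)\,\widetilde\eta(dz,dt),
\end{equation}
with $u(0)=P_Nu_0$. Its coefficients are Lipschitz on bounded sets, so it has a unique local solution, adapted to the noise. The projection $P_N$ does not increase any weighted norm. It\^o's formula therefore gives
\begin{equation}\label{Ito}
d|u|_m^2\le\big(\cE_m(u)+C|u|_m^2-2\langle B(u,u),mu\rangle\big)dt+dM .
\end{equation}
Take $m=1$ and use (B1), Lemma \ref{Lnoise} and \eqref{Gr}. We see that the solution is global, and that
\begin{equation}\label{energy}
\mP\big(\sup_{t\le T}|u|>R\big)\le e^{CT}|u_0|^2R^{-2}.
\end{equation}
In the setting of Theorem \ref{T1} we also have $\cR=0$, $\langle B(u,u),\Delta u\rangle=0$ and $\cE_{|\cdot|^2}=0$. Hence in that setting
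\begin{equation}\label{enst}
d|\omega|_{L^2}^2\le dM .
\end{equation}

\begin{proposition}\label{Papr}
In the setting of Theorem \ref{T1}, let $u_0$ range over a compact subset of $H^s$. In the setting of Theorem \ref{T2}, let it range over a bounded subset of $H$. There is a weight $m$ such that, for each $T$, the quantity
\begin{equation}\label{apr}
\sup_{t\le T}\big(|u|^2+|u|_m^2\big)+\int_0^T\|u\|_\mu^2\,dt
\end{equation}
is bounded in probability for the solutions of \eqref{Gal}, uniformly in $u_0$, $\eps$ and $N$. In the setting of Theorem \ref{T1}, we have $m(r)/[r]^{2s}\to\infty$, and $\sup_{t\le T}t|\omega(t)|_{L^2}$ is also uniformly bounded in probability.
\end{proposition}

\begin{proof}
We repeatedly use that if $\chi/(\theta m)\to0$ at infinity, then
\begin{equation}\label{abs}
\|u\|_\chi^2\le\delta\|u\|_{\theta m}^2+C_\delta|u|_m^2\qquad\text{for every }\delta>0 .
\end{equation}
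In the setting of Theorem \ref{T1}, compactness gives radii $r_j\uparrow\infty$ with $|P_{r_j}^\perp u_0|_{H^s}^2\le4^{-j}$ for all the data. Choose a weight $m_1\ge1$ that increases to infinity so slowly that
\[
m_1(r_j)\le2^j,\qquad0\le m_1'(r)\le(1-s)\frac{m_1(r)}{[r]\lambda(r)} .
\]
Then $m=[\cdot]^{2s}m_1$ is admissible and nondecreasing, and $|u_0|_m$ is bounded. In the setting of Theorem \ref{T2}, take $m=\lambda^{2a-1}$. In all cases the noise is coercive at $m$, by Lemma \ref{Lnoise}.

\emph{Theorem \ref{T1}(a) and Theorem \ref{T2}.} Here $m$ is slow and $\theta m\ge\mu$. Let $\tau_R=\inf\{t:|u(t)|>R\}$. Since $\theta\lambda\to\infty$, we may combine \eqref{Ito}, \eqref{coer}, \eqref{Bslow} and \eqref{abs} to get
\begin{equation}\label{main}
d|u|_m^2+c\|u\|_{\theta m}^2\,dt\le C_R|u|_m^2\,dt+dM\qquad\text{on }[0,\tau_R].
\end{equation}
The bound on \eqref{apr} follows from \eqref{Gr} and \eqref{energy}.

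In the case of Theorem \ref{T1}(a), inequality \eqref{main} also holds for the slow admissible weight $1/\theta$. Multiplying it by $t$, and using $|u|_{1/\theta}\le C\|u\|_\mu$, we get
\[
d\big(t|u|_{1/\theta}^2\big)+ct|u|_{H^1}^2dt\le C_{R,T}\|u\|_\mu^2\,dt+dM\qquad\text{on }[0,T\wedge\tau_R].
\]
By \eqref{main} and \eqref{Gr}, $\mE\int_0^{T\wedge\tau_R}\|u\|_\mu^2dt\le C_{R,T}$. A second application of \eqref{Gr} gives
\begin{equation}\label{tH1}
\mE\int_0^{T\wedge\tau_R}t|u|_{H^1}^2\,dt\le C_{R,T}.
\end{equation}

\emph{Theorem \ref{T1}(b).} Here $\theta\ge c[\cdot]^{-s}$, so $\theta^2m\to\infty$. Consequently $\sqrt m/(\theta m)\to0$ and $\theta m\ge c\max(1,\mu)$. Now let $\tau_R=\inf\{t:|u(t)|_m>R\}$. Using \eqref{Bpos} in place of \eqref{Bslow}, we again obtain \eqref{main}. By \eqref{Gr},
\begin{equation}\label{loc}
\mE\int_0^{T\wedge\tau_R}\big(|u|_{H^1}^2+\|u\|_\mu^2\big)dt\le C_{R,T},\qquad\mP(\tau_R<t_R)\le CR^{-2},
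\end{equation}
where $t_R=\min(T,1/C_R)$. In particular \eqref{tH1} holds.

By \eqref{loc}, there is a deterministic time $t_0<t_R$, possibly depending on $u_0,\eps,N$, with
\[
\mE\big[\mathbf 1_{\{t_0<\tau_R\}}|u(t_0)|_{H^1}^2\big]\le C_{R,T}/t_R .
\]
From time $t_0$ on, and on the event $\{t_0<\tau_R\}$, apply \eqref{Gr} to $|u|^2+|\omega|_{L^2}^2$. This is possible by \eqref{enst} and by \eqref{Ito} with $m=1$. Since $|u|_m\le C|u|_{H^1}$, we find for $R'>R$
\[
\mP\big(\sup_{t\le T}|u|_m>R'\big)\le CR^{-2}+C'_{R,T}(R')^{-2}.
\]
Choosing first $R$ and then $R'$ large shows that $\sup_{t\le T}|u|_m$ is uniformly bounded in probability. Together with \eqref{loc}, this bounds \eqref{apr}.

\emph{The vorticity.} In both cases of Theorem \ref{T1}, $\mP(\tau_R<T)\to0$ uniformly as $R\to\infty$. By \eqref{enst}, $d(t^2|\omega|_{L^2}^2)\le2t|\omega|_{L^2}^2dt+dM$. The last assertion follows from \eqref{Gr} and \eqref{tH1}.
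\end{proof}

In the next statement, a solution of \eqref{Gal} with $N=\infty$ means a regular solution of \eqref{eq}.

\begin{proposition}\label{Pstab}
In the setting of either theorem, let $u$ and $\tilde u$ solve \eqref{Gal} with parameters $(\eps,N)$ and $(\tilde\eps,\tilde N)$, where $1\le N,\tilde N\le\infty$. For $R\ge2$, set
\[
g=1+\|u\|_\mu^2+\|\tilde u\|_\mu^2,\qquad\tau=\inf\Big\{t:\ |u(t)|+|\tilde u(t)|>R\ \text{ or }\int_0^tg\,dt'>R\Big\}.
\]
There is $\gamma_R>0$, independent of the solutions and of the parameters, with the following property. If $\delta,\zeta\in(0,1]$ and
\[
|u(0)-\tilde u(0)|_{m_0}^2+|\eps-\tilde\eps|+\min(N,\tilde N)^{-1/4}\le\delta,
\]
then
\[
\mP\Big(\sup_{t\le\tau}|u-\tilde u|_{m_0}^2>\zeta\Big)\le eR^2\zeta^{-1}\delta^{\gamma_R}.
\]
\end{proposition}

\begin{proof}
Let $w=u-\tilde u$ and $Y=|w|_{m_0}^2$. Note that $|v|_{H^{3/4}}\le C\|v\|_\mu$. By \eqref{bdd} and \eqref{B0}, It\^o's formula applies in $H^{-1/2}$.

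We regard the projections in \eqref{Gal} and the difference of the viscosities as errors. Before time $\tau$, \eqref{B0} gives
\begin{gather*}
|\langle B(u,u),m_0P_N^\perp w\rangle|\le C|u|\,|u|_{H^{1/2}}|P_N^\perp w|_{H^{1/2}}\le CRN^{-1/4}g,\\
|\eps-\tilde\eps|\,|\langle\Delta\tilde u,m_0w\rangle|\le C\delta g .
\end{gather*}
The part of the noise coefficient of $u$ removed by $P_N$ has squared norm in $H^{-1/2}$ at most
\[
N^{-1/2}\Gamma_{[\cdot]^{-1/2}}(u)\le CN^{-1/2}g,
\]
by \eqref{bdd}. Also $\Gamma_{m_0}(w)\le Cg$. The same bounds hold for $\tilde u$ and $\tilde N$. By the Cauchy--Schwarz inequality, the rate of the predictable quadratic variation of $w$ is at most $\Gamma_{m_0}(w)+C\delta g$.

Since $B(u,u)-B(\tilde u,\tilde u)=B(u,w)+B(w,\tilde u)$, we obtain on $[0,\tau]$
\begin{align*}
dY&\le\big(\cE_{m_0}(w)+CY+2T_{m_0}(u,w)+2T_{m_0}(\tilde u,w)+CR\delta g\big)dt+dM\\
&\le CRg\big(|w|_{\lambda m_0}^2+\delta\big)dt+dM .
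\end{align*}
The second line follows from \eqref{coer}, \eqref{Bdiff} and Young's inequality.

If $Y>0$, apply Jensen's inequality to the probability measure $Y^{-1}m_0|\widehat w|^2dn$. Since $[n]m_0(n)=1$, it gives
\[
|w|_{\lambda m_0}^2\le Y\log\big(|w|^2/Y\big).
\]
Before time $\tau$ we have $|w|\le R$ and $Y+\delta\le R^2/3+1\le R^2$. The function $y\log(eR^2/y)$ is increasing on $(0,R^2]$. Hence $Z=(Y+\delta)/(eR^2)$ satisfies $\log(1/Z)\ge1$ before $\tau$, and
\[
dZ\le C_R\,g\,Z\log(1/Z)\,dt+dM\qquad\text{on }[0,\tau].
\]

With this constant $C_R$, define
\[
\beta(t)=\exp\Big(C_R\int_0^tg\,dt'-C_RR\Big),\qquad\gamma_R=\beta(0).
\]
On $[0,\tau]$ we have $\beta\le1$, so $z\mapsto z^\beta$ is concave. The second order term and the jump corrections in It\^o's formula for $Z^\beta$ are therefore nonpositive, and
\[
d(Z^\beta)\le\beta Z(t-)^{\beta-1}dZ+C_R\,g\,\beta Z^\beta\log Z\,dt\le\beta Z(t-)^{\beta-1}dM .
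\]
Thus $Z^\beta$, stopped at $\tau$, is a nonnegative supermartingale. Its initial value is at most $\delta^{\gamma_R}$. If $Y>\zeta$, then $Z^\beta\ge\min(1,Z)\ge\zeta/(eR^2)$. The maximal inequality completes the proof.
\end{proof}

\begin{proposition}\label{Punc}
In the setting of Theorem \ref{T1}(b), any two solutions of \eqref{eq} with the same initial value and with c\`adl\`ag paths in $H^s$ coincide.
\end{proposition}

\begin{proof}
Let $u,\tilde u$ be the solutions, $w=u-\tilde u$ and $m=[\cdot]^{2s-2}$. This weight is admissible because $s>\alpha$. Since $\theta\ge c[\cdot]^{-s}$, coercivity gives
\[
\cE_m(w)\le-c|w|_{H^{s/2}}^2+C|w|_m^2 .
\]
Apply \eqref{Bunc} to $P_N^\perp v$ with $\sigma=s$, and to $P_Nv$ with $\sigma=3s/2$. This yields
\[
T_m(v,w)\le C|P_N^\perp v|_{H^s}|w|_{H^{s/2}}^2+C_N|v|\,|w|_{H^{s/4}}^2 .
\]
Moreover $|w|_{H^{s/4}}^2\le\delta|w|_{H^{s/2}}^2+C_\delta|w|_m^2$ for every $\delta>0$. So there is $\delta_0>0$, independent of $N$, such that the conditions
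\begin{equation}\label{small}
|P_N^\perp u|_{H^s}+|P_N^\perp\tilde u|_{H^s}\le\delta_0,\qquad|u|+|\tilde u|\le N
\end{equation}
imply
\begin{equation}\label{mono}
\cE_m(w)-2\langle B(u,u)-B(\tilde u,\tilde u),mw\rangle\le C_N|w|_m^2 .
\end{equation}
Let $\tau_N$ be the first time at which \eqref{small} fails. By \eqref{bdd} and \eqref{B0}, It\^o's formula applies in $H^{s-1}$. Then \eqref{mono} and \eqref{Gr} give $w=0$ on $[0,\tau_N]$. A c\`adl\`ag path has relatively compact range on bounded intervals, so $\tau_N\to\infty$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
\emph{Uniqueness.} For two regular solutions, apply Proposition \ref{Pstab} with $N=\tilde N=\infty$. Let $\delta\to0$ and then $R\to\infty$.

\emph{Existence.} Fix $u_0$ and $\eps$, and let $u^N$ solve \eqref{Gal}. By Proposition \ref{Papr}, the stopping time $\tau$ of Proposition \ref{Pstab} satisfies $\mP(\tau<T)\to0$ as $R\to\infty$, uniformly in $N$ and $\tilde N$. Hence $(u^N)$ is Cauchy in probability for the norm $\sup_{t\le T}|\cdot|_{H^{-1/2}}$, for every $T$. Its limit $u$ is adapted to the noise and is c\`adl\`ag in $H^{-1/2}$.

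The quantities in Proposition \ref{Papr} are lower semicontinuous for this convergence. So their bounds in probability hold for $u$ as well, uniformly in $u_0$ and $\eps$. This gives \eqref{reg} and Theorem \ref{T1}(iv).

For all $\delta,\zeta>0$ we have
\begin{equation}\label{int1}
|w|_{H^{-\delta}}^2\le\zeta|w|^2+C_{\delta,\zeta}|w|_{m_0}^2,\qquad|w|_{H^{1-\delta}}^2\le\zeta\|w\|_\mu^2+C_{\delta,\zeta}|w|_{m_0}^2 .
\end{equation}
In particular $u^N\to u$ in $L^2(0,T;H^{1/2})$ in probability. By \eqref{B0}, the drift of \eqref{Gal} converges in probability to that of \eqref{eq}, in $L^1(0,T;H^{-3/2})$. By \eqref{bdd}, the stochastic integrals converge in probability in $H^{-1/2}$, uniformly on $[0,T]$. So $u$ is a regular solution.

In the setting of Theorem \ref{T1}, the weight of Proposition \ref{Papr} satisfies $m/[\cdot]^{2s}\to\infty$. Therefore
\begin{equation}\label{int2}
|w|_{H^s}^2\le\zeta|w|_m^2+C_\zeta|w|_{m_0}^2\qquad\text{for all }\zeta>0 .
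\end{equation}
It follows that $\sup_{t\le T}|u^N-u|_{H^s}\to0$ in probability. This gives the path regularity in (i). Assertion (ii) then follows from Proposition \ref{Punc}.

\emph{Continuous dependence.} The data $u_0^j,u_0$ form a compact subset of $H^s$ in Theorem \ref{T1}, and a bounded subset of $H$ in Theorem \ref{T2}. So \eqref{apr} is bounded in probability for $u^j$ and $u$, uniformly in $j$ and with a single weight $m$. Proposition \ref{Pstab} gives $\sup_{t\le T}|u^j-u|_{m_0}\to0$ in probability. The stated convergences follow from \eqref{int2} and \eqref{int1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pcut}]
Let $\kappa_K=\int_{|k|>K}q\,dk$, which tends to zero. The discarded part of the noise is the noise of the same type with spectrum $q\mathbf 1_{\{|k|>K\}}$. Its correction term has symbol at most $\kappa_K|n|^2$, and its quadratic form satisfies
\[
\Gamma_1^{>K}(v)\le\kappa_K|\operatorname{curl}v|_{L^2}^2 .
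\]
For (V) this follows by taking the trace in \eqref{cov}. For (J) it follows from $|G(v,z)|\le|k|^{-1}|\operatorname{curl}v|_{L^2}$, which holds because $\Phi_z$ is the time-one map of a divergence free field bounded by $|k|^{-1}$.

The retained part obeys the same bound with $4\kappa$ in place of $\kappa_K$. Hence $d|u^K|^2\le4\kappa|\omega_0|_{L^2}^2dt+dM$, and $\sup_{t\le T}|u^K|_{H^1}$ is bounded in probability uniformly in $K$. By \eqref{energy}, \eqref{enst}, \eqref{Gr} and lower semicontinuity, $\sup_{t\le T}|u|_{H^1}$ is also finite almost surely.

It suffices to consider $s\in(2\alpha,1)$. Let $m=[\cdot]^{2s-2}$ and $w=u-u^K$, and stop when $|u|_{H^1}+|u^K|_{H^1}$ exceeds $R$. Before that time, \eqref{small} holds for $u$ and $u^K$ with some $N=N(R)$. Treating the discarded noise as an error, as in Proposition \ref{Pstab}, we deduce from \eqref{mono} that
\[
d|w|_m^2\le C_R\big(|w|_m^2+\kappa_K^{1/2}\big)dt+dM .
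\]
By \eqref{Gr}, letting $K\to\infty$ and then $R\to\infty$, we get $\sup_{t\le T}|w|_{H^{s-1}}\to0$ in probability. Interpolation with the bounds in $H^1$ completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BG} M. Bagnara, L. Galeati, Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise, preprint.

\bibitem{BGM} M. Bagnara, L. Galeati, M. Maurelli, Regularization by rough Kraichnan noise for the generalised SQG equations, arXiv:2405.12181.

\bibitem{BMR} D. Barbato, F. Morandin, M. Romito, Global regularity for a slightly supercritical hyperdissipative Navier--Stokes system, Anal. PDE 7 (2014).

\bibitem{BGV} S. Bechtel, F. Germ, M. Veraar, An extended variational setting for critical SPDEs with L\'evy noise, arXiv:2412.17420.

\bibitem{BFM} Z. Brze\'zniak, F. Flandoli, M. Maurelli, Existence and uniqueness for stochastic 2D Euler flows with bounded vorticity, Arch. Ration. Mech. Anal. 221 (2016).

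\bibitem{BLZ} Z. Brze\'zniak, W. Liu, J. Zhu, Strong solutions for SPDE with locally monotone coefficients driven by L\'evy noise, Nonlinear Anal. Real World Appl. 17 (2014).

\bibitem{CM} I. Chueshov, A. Millet, Stochastic 2D hydrodynamical type systems: well posedness and large deviations, Appl. Math. Optim. 61 (2010).

\bibitem{CoMa} M. Coghi, M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity, arXiv:2308.03216.

\bibitem{Fl} F. Flandoli, \emph{Random Perturbation of PDEs and Fluid Dynamic Models}, Lecture Notes in Math. 2015, Springer, 2011.

\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, Scaling limit of stochastic 2D Euler equations with transport noises to the deterministic Navier--Stokes equations, J. Evol. Equ. 21 (2021).

\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola, Well-posedness of the transport equation by stochastic perturbation, Invent. Math. 180 (2010).

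\bibitem{FLT} G. Furioli, P.-G. Lemari\'e-Rieusset, E. Terraneo, Unicit\'e dans $L^3(\mR^3)$ et d'autres espaces fonctionnels limites pour Navier--Stokes, Rev. Mat. Iberoam. 16 (2000).

\bibitem{Ga} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020).

\bibitem{GGM} L. Galeati, F. Grotto, M. Maurelli, Anomalous regularization in Kraichnan's passive scalar model, arXiv:2407.16668.

\bibitem{GL} L. Galeati, D. Luo, Weak well-posedness by transport noise for a class of 2D fluid dynamics equations, arXiv:2305.08761.

\bibitem{GR} V. Giri, R.-O. Radu, The Onsager conjecture in 2D: a Newton--Nash iteration, Invent. Math. 238 (2024).

\bibitem{GK} I. Gy\"ongy, N. V. Krylov, On stochastic equations with respect to semimartingales II. It\^o formula in Banach spaces, Stochastics 6 (1982).

\bibitem{JL} S. Jiao, D. Luo, On the pathwise uniqueness of stochastic 2D Euler equations with Kraichnan noise and $L^p$-data, arXiv:2406.07167.

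\bibitem{LJR} Y. Le Jan, O. Raimond, Integration of Brownian vector fields, Ann. Probab. 30 (2002).

\bibitem{LM} P.-L. Lions, N. Masmoudi, Uniqueness of mild solutions of the Navier--Stokes system in $L^N$, Comm. Partial Differential Equations 26 (2001).

\bibitem{PYZ} X. Peng, J. Yang, J. Zhai, Well-posedness of stochastic 2D hydrodynamics type systems with multiplicative L\'evy noises, Electron. J. Probab. 27 (2022).

\bibitem{RSZ} M. R\"ockner, S. Shang, T. Zhang, Well-posedness of stochastic partial differential equations with fully local monotone coefficients, arXiv:2206.01107.

\bibitem{Sz} L. Sz\'ekelyhidi Jr., Weak solutions to the incompressible Euler equations with vortex sheet initial data, C. R. Math. Acad. Sci. Paris 349 (2011).

\bibitem{SW} L. Sz\'ekelyhidi Jr., E. Wiedemann, Young measures generated by ideal incompressible fluid flows, Arch. Ration. Mech. Anal. 206 (2012).

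\bibitem{Tao} T. Tao, Global regularity for a logarithmically supercritical hyperdissipative Navier--Stokes equation, Anal. PDE 2 (2009).

\bibitem{Yud} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\bibitem{ZLF} V. E. Zakharov, V. S. L'vov, G. Falkovich, \emph{Kolmogorov Spectra of Turbulence I}, Springer, 1992.

\end{thebibliography}
\end{document}
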